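\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{kt}{Kahle's theorem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\widetilde{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Connectivity of random flag complexes]{Sharp connectivity thresholds for random flag complexes in growing dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

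\begin{abstract}
For fixed $k$, Kahle found the sharp threshold above which the random flag complex $X \sim X(n,p)$ has $H^k(X,\Q)=0$. We show that his formula remains correct when $k$ tends to infinity at any rate, provided that $p$ is bounded away from $1$, and that it is then the threshold for $k$-connectivity. For $p\ge n^{-1/(\log\log n)^{100}}$ we determine the connectivity of $X$ exactly, also inside the critical windows: with high probability it is two less than the size of the smallest maximal clique. In particular this holds for the flag complex of almost every graph.
\end{abstract}

\maketitle

\section{Introduction}

Let $G\sim G(n,p)$ be the random graph on $V=\{1,\dots,n\}$ whose edges appear independently with probability $p=p(n)$. An event holds {\it with high probability (w.h.p.)} if its probability tends to $1$ as $n\to\infty$. Erd\H{o}s and R\'enyi \cite{ER} showed that $G$ becomes connected at $p\sim \log n/n$, where its isolated vertices disappear.

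The {\it flag complex} $X=X(G)$ has the cliques of $G$ as its faces, and we write $X\sim X(n,p)$. In degree $k$ the role of isolated vertices is played by maximal cliques with $k+1$ vertices. The main result of \cite{K14} locates the corresponding threshold.

\begin{kt}
Fix $k\ge1$ and $\epsilon>0$. If $np^{k+1}\ge(k/2+1+\epsilon)\log n$, then w.h.p.\ $H^k(X,\Q)=0$. If $np^k\ge k+1+\epsilon$ and $np^{k+1}\le(k/2+1-\epsilon)\log n$, then w.h.p.\ $H^k(X,\Q)\neq0$.
\end{kt}

Since $k$ is fixed, these transitions occur at $p\le n^{-c}$. For a uniformly random graph the first homology appears in a degree of order $\log n$, which the theorem does not reach. Our main result treats all growing degrees. It also replaces rational acyclicity by {\it $k$-connectivity}, the vanishing of $\pi_i(X)$ for all $i\le k$, which implies that reduced homology vanishes through degree $k$ with any coefficients.

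\begin{theorem}\label{thm:main}
Fix $\epsilon>0$ and $p_0<1$. Let $k=k(n)\to\infty$, $p\le p_0$, and $X\sim X(n,p)$.
\begin{enumerate}
\item If
$$p\ge\left(\frac{(1+\epsilon)(\frac k2+1)\log n}{n}\right)^{1/(k+1)},$$
then w.h.p.\ $X$ is $k$-connected.
\item If
$$\left(\frac{(1+\epsilon)(\frac k2+1)\log n}{n}\right)^{1/k}\le p\le\left(\frac{(1-\epsilon)(\frac k2+1)\log n}{n}\right)^{1/(k+1)},$$
then w.h.p.\ $H^k(X,\Q)\ne0$.
\end{enumerate}
\end{theorem}

Unless $k$ grows very slowly, we can remove the $\epsilon$ altogether. Let $\mu=\mu(G)$ be the least number of vertices in a maximal clique of $G$.

\begin{theorem}\label{thm:exact}
Fix $p_0<1$ and let $n^{-1/(\log\log n)^{100}}\le p\le p_0$. Then w.h.p.\ $X$ is $(\mu-2)$-connected and $H^{\mu-1}(X,\Q)\neq0$. Moreover, w.h.p.\ the $(\mu-1)$-skeleton of $X$ is Cohen--Macaulay over $\Z$.
\end{theorem}

\begin{corollary}\label{cor:half}
For $X\sim X(n,1/2)$, w.h.p.\ the largest $k$ such that $X$ is $k$-connected is
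$$\lfloor \log_2 n-2\log_2\log_2 n+\log_2\log_2 e+o(1)\rfloor .$$
\end{corollary}

\subsection{Earlier work}

If every $2k+2$ vertices of a graph have a common neighbor, its flag complex is $k$-connected; this is due to Meshulam \cite{Mes}, and the homotopical form is proved in \cite{K09}. It shows that $X(n,1/2)$ is $(1/2-o(1))\log_2n$-connected, which is half of the value in Corollary \ref{cor:half}. For fixed $k$ one can do a little better.

\begin{theorem}[{\cite[Theorem 3.4]{K09}}]\label{thm:prev}
If $k\ge1$ is fixed and $np^{2k+1}-(2k+1)\log n\to\infty$, then w.h.p.\ $X$ is $k$-connected.
\end{theorem}

Mehta \cite{Meh} recently improved the exponent $1/(2k+1)$ to $2/(4k-1)$ for fixed $k\ge2$. DeMarco, Hamm and Kahn \cite{DHK} found the sharp threshold for $H_1(X,\Z/2)$. For constant $p$, Clark and Johnson \cite{CJ} showed that $\mu$, the independent domination number of the complement of $G$, is concentrated on two values.

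The proof in \cite{K14} uses Garland's spectral method \cite{Gar}, which does not see torsion. We use no eigenvalues. A new vertex cones off a random induced subcomplex, and we bound from below the proportion of homology that this kills. The idea of lowering a rank step by step, while controlling the relevant primes by Hadamard's inequality (compare Kalai \cite{Kal}), comes from the work of Hoffman, Kahle and Paquette \cite{HKP} on Linial--Meshulam complexes, sharpened in \cite{LP,NP}. Mehta \cite{Meh} applies it to the edges of a flag complex, together with the Mayer--Vietoris sequence for adding a vertex. The main new ingredients here are a restriction inequality for cycles (Lemma \ref{lem:restrict}) and a way to apply it to vertex sets so small that many links do have homology.

\medskip

Section \ref{sec:cliques} contains estimates for cliques, and Section \ref{sec:cycles} treats cycles in random induced subcomplexes. We prove vanishing above the threshold in Section \ref{sec:van} and in the critical window in Section \ref{sec:window}. Section \ref{sec:non} deals with non-vanishing and completes the proofs. Section \ref{sec:comments} lists what remains open.

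\section{Preliminary calculations for cliques}\label{sec:cliques}

From now on $p\le p_0$, where we may assume $1/2\le p_0<1$. Implied constants may depend on $p_0$, and $n$ is large. Put $\ell=\log(1/p)$. Until the proofs of the main theorems we assume that
\begin{equation}\label{eq:stand}
k\to\infty,\qquad k\ell\sim\log n,
\end{equation}
and we set
$$D_0=k^2\ell/2\sim\tfrac k2\log n,\qquad g=\lceil\log^3k\rceil .$$
Thus $k=O(\log n)$ and $n^{k+2}=e^{O(D_0)}$. Let $N(\tau)$ be the set of common neighbors of $\tau\subseteq V$. A {\it $\theta$-thinning} of a set keeps each element independently with probability $\theta$.

Let $f_d=\binom n{d+1}p^{\binom{d+1}2}$ be the expected number of $d$-faces. Taking logarithms gives
\begin{equation}\label{eq:f}
\sum_{d\le k+1}f_d=e^{(1+o(1))D_0},\qquad f_d=e^{(1+o(1))D_0}\quad\text{if } d\sim k .
\end{equation}
If $np^{k+1}=\Theta(D_0)$, then $\log n=k\ell+O(\ell\log k)$, and so
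\begin{equation}\label{eq:ffine}
\log f_k=\bigl(1+O(k^{-1}\log k)\bigr)D_0 .
\end{equation}

\subsection{Faces with few neighbors}

Two distinct sets $\sigma,\sigma'$ of equal size are {\it near} if $|\sigma\setminus\sigma'|<2g$.

\begin{lemma}\label{lem:low}
Let $d\le k$, let $S$ be an $s$-thinning of $V$, and suppose that $D=snp^{d+1}\ge(1-o(1))D_0$. Call a $d$-face {\rm low} if it has at most $k^{-1/5}D$ common neighbors in $S$. With probability $1-e^{-\Omega(D)}$ no two low faces are near. If $D\ge(1+\epsilon)D_0$ with $\epsilon>0$ fixed, then w.h.p.\ no face is low.
\end{lemma}

\begin{proof}
A given face is low with probability at most $e^{-(1-o(1))D}$. For two distinct faces, the number of other vertices of $S$ in $N(\sigma)\cup N(\sigma')$ is binomial with mean at least $(2-p_0-o(1))D$. So both are low with probability at most $e^{-(2-p_0-o(1))D}$. Only $(kn)^{O(g)}=e^{o(D)}$ sets are near a given one. Now use \eqref{eq:f}.
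\end{proof}

\subsection{Existence of maximal cliques}

\begin{lemma}\label{lem:second}
Let $h\sim k$, and let $W\subseteq V$ be a fixed set of size $wn$, where $w\ge D_0^{-3}$. If $w^hf_{h-1}e^{-np^h}\to\infty$, then w.h.p.\ $W$ contains a maximal clique of $G$ with $h$ vertices.
\end{lemma}

\begin{proof}
Let $Z$ count these cliques, and put $D=np^h$. Then $D\le(1+o(1))D_0$ and $\EE Z\sim w^hf_{h-1}e^{-D}$. Two $h$-sets meeting in $i<h$ vertices are both counted with probability at most $p^{2\binom h2-\binom i2}(1-2p^h+p^{2h-i})^{n-2h}$. Such pairs therefore contribute at most $(1+o(1))T_i$ to $\EE Z^2/(\EE Z)^2$, where
$$T_i=(h^2/|W|)^i\,p^{-\binom i2}\exp\bigl((1+o(1))Dp^{h-i}\bigr).$$
We have $T_0=1+o(1)$ and $T_i\le n^{-i/2}$ for $1\le i\le h/2$. For $i=xh$ with $1/2<x<1$,
$$\log T_i\le\bigl(x^2-2x+p^{h-i}+o(1)\bigr)D_0=-\Omega(D_0),$$
because $p^{h-i}=o(1)$ if $h-i\ge\sqrt h$, while otherwise $x=1-o(1)$ and $p^{h-i}\le p_0$. The diagonal contributes $1/\EE Z$. Chebyshev's inequality finishes the proof.
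\end{proof}

\section{Cycles in random induced subcomplexes}\label{sec:cycles}

Complexes are finite and contain the empty face. Unless coefficients are shown, chains are augmented and integral, so $\HH_{-1}(\{\emptyset\})=\Z$. We write $Z_j(Y)$ for the group of $j$-cycles of $Y$, and $Y[S]$ for the complex of faces of $Y$ contained in $S$.

\subsection{Bases}

A set $A$ is a {\it $j$-base} of $Y$ if
$$\HH_i(\lk_Y(\rho)[A])=0\quad\text{for all }\rho\in Y\text{ and all } i\le j-|\rho| .$$
Adding a vertex $v$ of $Y$ to $A$ attaches to $Y[A]$ a cone over $\lk_Y(v)[A]$. The resulting long exact sequence gives the first two of the following facts, and the third is immediate.
\begin{itemize}
\item[(B1)] Every superset of a $j$-base is a $j$-base.
\item[(B2)] Let $A$ be a $(j-1)$-base of the link of every vertex, and let $S\supseteq A$. Then $\HH_j(Y[A])\to\HH_j(Y[S])$ is onto. If also $\HH_i(Y[S])=0$ for $i\le j$, then $S$ is a $j$-base.
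\item[(B3)] Let $Y'\subseteq Y$ contain the $(j-1)$-skeleton of $Y$. Suppose that each $j$-face of $Y$ outside $Y'$ lies in a $(j+1)$-face of $Y$ whose other $j$-faces are in $Y'$. Then $\HH_i(Y')\to\HH_i(Y)$ is onto for $i\le j$.
\end{itemize}

Say that $A$ {\it $m$-generates} $\HH_j(Y)$ if this group is generated by cycles each of which involves fewer than $m$ vertices outside $A$ in total.

\begin{lemma}\label{lem:gen}
Let $m\ge1$, let $A$ be a $(j-1)$-base of $Y$, and let $Y'\subseteq Y$ be such that $\HH_j(Y')\to\HH_j(Y)$ is onto. If $\HH_{j-|\rho|}(\lk_{Y'}(\rho)[A])=0$ for all $\rho\in Y'$ with $|\rho|\ge m$, then $A$ $m$-generates $\HH_j(Y)$.
\end{lemma}

\begin{proof}
For a complex $L$, let $L_i$ consist of the faces with at most $i$ vertices outside $A$. The $i$th quotient of this filtration has $q$th homology $\bigoplus_\rho\HH_{q-i}(\lk_L(\rho)[A])$, where $\rho$ runs over the faces of size $i$ disjoint from $A$. Taking $L=Y'$, we see that every class of $\HH_j(Y)$ is represented in $Y_{m-1}$.

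Let $z$ be a $j$-cycle of $Y_i$, where $1\le i<m$. For $|\rho|=i$ let $z_\rho$ be the part of $z$ on the faces $\sigma$ with $\sigma\setminus A=\rho$. Then $\partial z_\rho$ is a cycle of $L=Y[A\cup\rho]_{i-1}$. Since $A$ is a $(j-1)$-base, the filtration of $L$ shows that $\HH_{j-1}(L)=0$. So a chain of $L$ completes $z_\rho$ to a cycle of $Y[A\cup\rho]$. Subtracting these cycles from $z$ leaves a cycle of $Y_{i-1}$, and we repeat.
\end{proof}

\subsection{The restriction inequality}

Give the vertices independent uniform labels $x_v\in[0,1)$, independent of $G$, and let $V_t=\{v:x_v<t\}$. We call $t$ the {\it time} and let it run downwards. Let $\F_t$ be generated by $G$ and the sets $V_{t'}$ with $t'\ge t$. Given $\F_t$, for $t\le1$, the labels in $V_t$ are independent and uniform in $[0,t)$.

Fix times $0=a_{-2}<a_{-1}\le a_0\le a_1\le\cdots$. Define the {\it value} of a fixed complex $Y$ by $\val_{-2}(Y)=1$ and
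$$\val_j(Y)=\one[V_{a_j}\text{ is a $j$-base of }Y]\cdot\min_v\EE\bigl[\val_{j-1}(\lk_Yv)\mid V_{a_j}\bigr],$$
where $v$ runs over the vertices of $Y$. This is the probability of surviving against an adversary who passes to links one vertex at a time, without seeing the later sets. It is a function of $Y$ and the set $V_{a_j}$, and we use the same function when $Y$ is determined by $\F_{a_j}$. The value does not decrease when $Y$ is replaced by $Y[T]$ with $T\supseteq V_{a_j}$. Put
$$R_{-1}(t)=1,\qquad R_j(t)=\int_{a_{j-1}}^tR_{j-1}(t')\,dt' .$$
For a homomorphism $\phi$ from $Z_j(Y)$ to a vector space over any field, let $\rk_\phi(S)$ be the dimension of the span of $\phi(Z_j(Y[S]))$.

\begin{lemma}\label{lem:restrict}
Let $j\ge-1$ and $a_{j-1}<b\le s\le1$. Condition on $\F_s$, and let $Y$ have its vertices in $V_s$. Let $\mathcal M\in\F_{a_{j-1}}$ be an event that is preserved when labels in $V_s$ are lowered. Then for every $\phi$,
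$$\EE[\rk_\phi(V_b)\one_{\mathcal M}]\ge\frac{R_j(b)}{R_j(s)}\,\rk_\phi(V_s)\,\EE[\val_{j-1}(Y)\one_{\mathcal M}].$$
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=-1$ the rank is constant. Let $j\ge0$, write $\xi=\val_{j-1}(Y)$, and let $\mathcal M'$ be the event that $\mathcal M$ holds and $V_{a_{j-1}}$ is a $(j-1)$-base of $Y$. By (B1), $\mathcal M'$ is preserved when labels are lowered. For a vertex $v$ of $Y$ put
$$\Delta_v(t)=\rk_\phi(V_t\cup v)-\rk_\phi(V_t\setminus v),$$
and let $\EE_{v,t}$ denote expectation given $x_v=t$. We claim that for $a_{j-1}<t<b<t'<s$,
\begin{equation}\label{eq:switch}
R_{j-1}(t')\,\EE_{v,t}[\Delta_v(t)\one_{\mathcal M}]\ge R_{j-1}(t)\,\EE_{v,t'}[\Delta_v(t')\,\xi\,\one_{\mathcal M}].
\end{equation}

Since $\Delta_v(t)$ does not depend on $x_v$, the expectation on the left is at least $\EE_{v,t'}[\Delta_v(t)\one_{\mathcal M'}]$. So let $x_v=t'$, condition on $\F_{t'}$, and put $T=V_{t'}$. We may assume that $T$ is a $(j-1)$-base, as otherwise $\xi=0$. Let $L=\lk_Y(v)[T]$. For every $(j-1)$-base $S\subseteq T$ there is an exact sequence
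$$0\to Z_j(Y[S])\to Z_j(Y[S\cup v])\to Z_{j-1}(L[S])\to0 .$$
Taking $S=T$ and reducing $\phi$ modulo the span of $\phi(Z_j(Y[T]))$, we obtain a homomorphism $\psi$ on $Z_{j-1}(L)$ with $\rk_\psi(T)=\Delta_v(t')$. On $\mathcal M'$ we may take $S=V_t$, which gives $\Delta_v(t)\ge\rk_\psi(V_t)$. By induction, the conditional expectation of $\Delta_v(t)\one_{\mathcal M'}$ is at least $R_{j-1}(t)\Delta_v(t')/R_{j-1}(t')$ times that of $\val_{j-2}(L)\one_{\mathcal M'}$. The definition of the value gives
$$\EE[\val_{j-2}(L)\one_{\mathcal M'}\mid\F_{a_{j-1}}]\ge\xi\one_{\mathcal M},$$
and \eqref{eq:switch} follows.

Sum \eqref{eq:switch} over $v$ and integrate over $t$ and $t'$. The increments $\Delta_v(x_v)$ telescope. Writing $F=\EE[\rk_\phi(V_b)\one_{\mathcal M}]$, we get
\begin{align*}
(R_j(s)-R_j(b))F&\ge R_j(b)\,\EE\bigl[(\rk_\phi(V_s)-\rk_\phi(V_b))\,\xi\one_{\mathcal M}\bigr]\\
&\ge R_j(b)\bigl(\rk_\phi(V_s)\,\EE[\xi\one_{\mathcal M}]-F\bigr).\qedhere
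\end{align*}
\end{proof}

Call $Y$ {\it $\lambda$-exposed} in degree $j$ if, for a $p$-thinning $B$ of $V$,
$$\EE\rk_\phi(B)\ge\lambda p^{j+1}\rk_\phi(V)$$
for every $\phi$ that vanishes on boundaries. This property depends only on the $(j+1)$-skeleton of $Y$. The complex $\{\emptyset\}$ is $1$-exposed in degree $-1$.

\begin{lemma}\label{lem:exposed}
Let $Y$ be determined by $\F_u$ and have its vertices in $V_u$. Let $-1\le I<j$, and suppose that $a_i/(i+2)$ is nondecreasing for $-1\le i\le I$ and that $a_I=\dots=a_{j-1}<pu$. Let $p\le a<1$, and let $\mathcal A$ be an event on which $V_{au}$ $m$-generates $\HH_j(Y)$. Then $Y$ is $\lambda$-exposed in degree $j$, where
$$\lambda=\Gamma\,\Bigl(1-\frac{a_I}{pu}\Bigr)^{j-I}\,\EE[\val_{j-1}(Y)\one_{\mathcal A}\mid\F_u].$$
One may take $\Gamma=1/a$ if $m=1$, and $\Gamma=e^{m/20}$ if $(1-a)j\ge1.4m$.
\end{lemma}

\begin{proof}
Condition on $\F_u$, fix $\phi$, and let $a\le b<1$. Lemma \ref{lem:restrict}, applied given $\F_{bu}$, shows that
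$$\EE\rk_\phi(V_{pu})\ge\frac{R_j(pu)}{R_j(bu)}\,\EE[\rk_\phi(V_{bu})\val_{j-1}(Y)].$$
Now condition on $V_{au}$ and its labels, which fixes the value. If $V_{au}$ $m$-generates, choose $\rk_\phi(V)$ of the generating cycles with independent images. Each lies in $V_{bu}$ with probability at least $((b-a)/(1-a))^{m-1}$.

Clearly $R_j(bu)\le(bu)^{j+1}/(j+1)!$. Next, $(j+1)!R_j(t)/t^{j+1}$ is the probability that, of $j+1$ uniform points in $[0,t]$, at most $i$ lie below $a_{i-1}$ for each $0\le i\le j$. It suffices that the first $I+2$ points satisfy this for $i\le I+1$, and that the other points exceed $a_I$. Put $c=a_I/(I+2)$, so that $a_i\le(i+2)c$. For the times $(i+2)c$ the recursion has the solution $t^i(t-(i+1)c)/(i+1)!$, a formula of Daniels \cite{Dan}. Hence the probability is at least $(1-a_I/t)^{j-I}$.

This proves the lemma with $\Gamma=b^{-j-1}((b-a)/(1-a))^{m-1}$. Take $b=a$ in the first case. In the second, $b=1-(1-a)/4$ gives $\Gamma\ge e^{0.35m}(3/4)^m\ge e^{m/20}$.
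\end{proof}

\subsection{Killing integral homology}

A family $\mathcal S$ of vertex sets {\it spans} $\HH_j(Y)$ if the images of the groups $\HH_j(Y[S])$, $S\in\mathcal S$, generate it.

\begin{lemma}\label{lem:pot}
Let $Y$ be $\lambda$-exposed in degree $j$ and have at most $N$ vertices, where $N\ge k$. There is a nonincreasing function $\Phi_Y(\mathcal S)\ge0$ such that $\Phi_Y(\emptyset)\le N^{O(j+2)}$, $\Phi_Y(\mathcal S)\ge1$ unless $\mathcal S$ spans, and for a $p$-thinning $B$ of $V$,
$$\EE\,\Phi_Y(\mathcal S\cup\{B\})\le\bigl(1-(1-1/k)\lambda p^{j+1}\bigr)\Phi_Y(\mathcal S).$$
\end{lemma}

\begin{proof}
Let $M$ be the quotient of $\HH_j(Y)$ by the images of the $\HH_j(Y[S])$. If $M$ is finite, some subfamily of at most $N^{j+1}$ sets already gives a finite quotient. That quotient embeds in the homology of the complex obtained by coning off the corresponding $Y[S]$, which has at most $2N^{2j+2}$ faces of dimension $j$. Hadamard's inequality for minors of the boundary matrix bounds its order by $(j+2)^{N^{2j+2}}$. So $\log_2|M|\le L:=(j+2)N^{2j+2}$.

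Put $\Phi_Y=\sum_{q\text{ prime}}\dim M/qM\le L$ if $M$ is finite, and $\Phi_Y=kL\dim M\otimes\Q$ otherwise. For a field $\mathbb F$ and the natural map $\phi\colon Z_j(Y)\to M\otimes\mathbb F$, adding $B$ lowers $\dim M\otimes\mathbb F$ by $\rk_\phi(B)$. This settles the finite case. In the infinite case, a drop of $i\ge1$ in rank lowers $\Phi_Y$ by at least $(k-1)Li$.
\end{proof}

We apply this with $B=N(y)$ for vertices $y\notin V_u$. Only $k^{O(1)}$ times $u$ will occur, all with $1-u\ge\log^{-6}n$. Outside an event of probability $e^{-\sqrt n}$ they all satisfy
\begin{equation}\label{eq:many}
|V\setminus V_u|\ge(1-1/k)(1-u)n .
\end{equation}
In \eqref{eq:kill} and Lemma \ref{lem:marked}, the events are understood to be intersected with \eqref{eq:many}.

Fix $\tau$ with $|\tau|\le k+1$. Let $Y$ be as in Lemma \ref{lem:pot}, determined by $V_u$ and $G[\tau\cup V_u]$, with vertices in $V_u\setminus\tau$. Revealing the other vertices one at a time shows that
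\begin{multline}\label{eq:kill}
\PP\bigl(\{N(y):y\in N(\tau),\ u\le x_y<u+\beta\}\text{ does not span }\HH_j(Y)\bigr)\\
\le N^{O(j+2)}\exp\bigl(-\lambda\beta np^{|\tau|+j+1}/2\bigr).
\end{multline}

\section{Vanishing homology}\label{sec:van}

Put $\eta=\exp(-k^{1/8})$. For Theorem \ref{thm:main} we need only part (a) of the next proposition, with $J=d=k$. The rest is for the critical window.

\begin{proposition}\label{prop:main}
Let $k/2\le J\le d\le k$ and $0<s\le1$. Suppose that $D=snp^{d+1}$ satisfies
$$(1-o(1))D_0\le D\le2D_0,\qquad D\ge(1+k^{-1/10})J^2\ell/2 .$$
There are numbers $0<t_{-1}<\dots<t_J=1$, with $t_j/(j+2)$ increasing, and a set of {\rm thin} $d$-faces, determined by $\F_s$ and low with respect to $V_s$, such that the following hold with probability at least $1-e^{-k/2}$. Here $K$ is the complex of faces of $X$ containing no thin face, and $\tau$ is any clique with $d-J$ vertices.
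\begin{enumerate}
\item[(a)] $V_s$ is a $J$-base of $\lk_K\tau$.
\item[(b)] No $(d+1)$-face contains two thin faces.
\item[(c)] If every $d$-face has a common neighbor in $V_s$, then $\val_J(X[N(\tau)\cap V_{s/p^2}])\ge\eta$ for the times $a_j=st_j$.
\end{enumerate}
\end{proposition}

The proof is an induction over links, in which a link that should be acyclic through degree $j$ may use only the vertices of $V_{st_j}$. Many such links are not acyclic. We mark a link as soon as its conditional probability of failure ceases to be negligible, and show that an adversary can reach too few marked links to find one that fails.

\subsection{States}

Let $j_0$ and $\Lambda$ be large constants depending only on $p_0$. For $-1\le j\le J$ put
$$t_j=\Bigl(\frac{j+2}{J+2}\Bigr)^{3/2}\Lambda^{-\max(j_0-j,0)},$$
and let $u_{-1}=0$ and $u_j=(t_{j-1}+t_j)/2$ for $j\ge0$. Further set
$$m_j=\begin{cases}0&j=-1,\\1&0\le j\le j_0,\\ \lceil\sqrt j\rceil&j>j_0,\end{cases}\qquad
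\lambda_j=\begin{cases}1&j=-1,\\ p_0^{-1/2}&0\le j\le g,\\ k^{10}&j>g,\end{cases}$$
\begin{gather*}
C=\lfloor k^{1/9}\rfloor,\qquad\kappa=k^{1/7}\ell,\qquad N_j=k^4Dp^{-j-4},\\
q_j=C(j+2)+1,\qquad\beta_j=(t_j-u_j)/q_j .
\end{gather*}
Then $t_j-u_j=\Omega(k^{-3/2})$, $\beta_j\ge k^{-3}$, $\log N_j=j\ell+O(\ell\log k)$, and
\begin{equation}\label{eq:kappa}
\kappa\le k^{-0.24}\beta_jD\qquad(j\le g).
\end{equation}

A {\it state} is a pair $\x=(\tau,r)$, where $\tau$ is a clique with $|\tau|\ge d-J$ and $r\ge0$ is an integer, whose {\it level} $j=d-r-|\tau|$ is at least $-1$. Its {\it type} is $(j,r)$. Its time and its {\it pool} are
$$t(\x)=sp^rt_j,\qquad Q(\x)=N(\tau)\cap V_{sp^{r-2}} .$$
We write $V^r_t=V_{sp^rt}$, and call $t$ the {\it scaled time} for states with index $r$.

A {\it descendant} of $\x$ is a state $(\tau',r')$ with $r'\ge r$ and $\tau\subseteq\tau'\subseteq\tau\cup Q(\x)$. This relation is transitive. The {\it children} of $\x$ are $(\tau,r+1)$ and the descendants $(\tau',r)$ with $1\le|\tau'\setminus\tau|\le m_j$. A state of level $-1$ has no children.

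Consider the complexes obtained from the $(j+1)$-skeleton of $X[N(\tau)\cap V^r_{u_j}]$ by choosing at most $C$ nonempty faces and deleting all faces that contain one of them. Let $\mathcal Y(\x)$ consist of those that are $\lambda_j$-exposed in degree $j$. If $|N(\tau)\cap V^r_{u_j}|>N_j$, let $\mathcal Y(\x)$ be empty instead. Then
\begin{equation}\label{eq:family}
\sum_{Y\in\mathcal Y(\x)}\Phi_Y(\emptyset)\le N_j^{O(C(j+2))},
\end{equation}
which is $e^{O(CD)}$ always, and at most $e^\kappa$ when $j\le g$.

A set $S$ {\it fails} $\x$ if $\{N(y):y\in S\cap N(\tau)\}$ does not span $\HH_j(Y)$ for some $Y\in\mathcal Y(\x)$. Failure passes to subsets. Cutting the scaled interval $[u_j,t_j)$ into $q_j$ equal parts divides $V^r_{t_j}\setminus V^r_{u_j}$ into $q_j$ {\it batches}. The state is {\it defective} if some batch fails it.

For $j\le g$ and $t_j\le t\le p^{-r}$, let $h_\x(t)$ be the probability that a $\beta_j/(t-u_j)$-thinning of $V^r_t\setminus V^r_{u_j}$ fails $\x$. This is the probability that a given batch fails, conditional on $\F_{sp^rt}$ and $V^r_{u_j}$. The state is {\it marked} at the largest scaled time $t$, if there is one, for which $h_\x(t)>e^{-\kappa}$. It is {\it marked by} $t$ if it is marked at a scaled time at least $t$. States of level above $g$ are never marked.

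As $t$ decreases, $h_\x(t)$ can rise only when a vertex leaves $V^r_t$. It then rises by a factor of at most $2$, since the thinning omits that vertex with probability at least $1/2$. Thus
\begin{equation}\label{eq:jump}
h_\x(t)\le2e^{-\kappa}\quad\text{if $\x$ is marked at a scaled time } t<p^{-r}.
\end{equation}

A $d$-face $\tau$ is {\it thin} if $(\tau,0)$ is marked at scaled time $1$, that is, if $(1-\beta_{-1})^{|N(\tau)\cap V_s|}>e^{-\kappa}$. Thin faces are low by \eqref{eq:kappa}.

\subsection{Few states are marked}

\begin{lemma}\label{lem:marked}
Fix a type $(j,r)$ with $j\le g$, and let $t\ge t_j$. Let $\sigma_1,\dots,\sigma_M$ be distinct sets of size $d-r-j$, no two near, with $M\le k^2$. Let $W$ contain them, with $|W|\le k^4$. Given $G[W]$ and the labels of $W$, the probability that all the $(\sigma_a,r)$ are states marked by $t$ is at most
$$\exp\bigl(-M(1-k^{-1/5})\lambda_j(t-u_j-2\beta_j)D\bigr).$$
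\end{lemma}

\begin{proof}
Drop the subscript $j$. Let $H_a(i)$ be the probability that a $1/(i+1)$-thinning of $V^r_{u+i\beta}\setminus V^r_u$ fails $(\sigma_a,r)$. If this state is marked at $t'$, then $H_a(i)>e^{-\kappa}$ for $i=\lfloor(t'-u)/\beta\rfloor$, by monotonicity. Fix such integers $i_1,\dots,i_M$.

For each $a$ take $b_a=\lceil(i_a+1)\log k\rceil$ independent thinnings as in the definition of $H_a(i_a)$. Discard $W$, and keep each other vertex only in the first of these thinnings that contains it. Call the resulting disjoint sets the {\it blocks} of $a$. Let $\Psi$ be the product, over all $a$ and all blocks $S$ of $a$, of
$$\sum_{Y\in\mathcal Y(\sigma_a,r)}\Phi_Y(\{N(y):y\in S\cap N(\sigma_a)\}).$$
If all the thinnings fail, so do all the blocks, and then $\Psi\ge1$. Hence $\EE\prod_aH_a(i_a)^{b_a}\le\EE\Psi$.

Condition on $V^r_u$ and $G[W\cup V^r_u]$, and reveal the other vertices one at a time. By \eqref{eq:family} the product starts at no more than $\exp(\kappa\sum b_a)$. Independently of its neighborhood, a vertex $y$ joins a block of $a$ with probability at least $(1-1/k)sp^ri_a\beta/(1-sp^ru)$. If it does, it lowers the factor of that block by an expected proportion of at least $(1-1/k)\lambda p^{d-r+1}$. We count this decrease only if $y\notin N(\sigma_{a'})$ for all $a'\ne a$. Then at most one decrease is counted for each $y$, and the expected proportion falls by at most $Mp^{d-r-j+2g}\le p^{d-r+1}/k$. With \eqref{eq:many} this gives
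$$\EE\Psi\le\exp\Bigl(\kappa\sum b_a-(1-O(1/k))\lambda\beta D\sum i_a\Bigr).$$
By Markov's inequality and \eqref{eq:kappa}, all the $H_a(i_a)$ exceed $e^{-\kappa}$ with probability at most $\exp(-(1-k^{-1/5})\lambda\beta D\sum i_a)$. Sum over $i_a\ge(t-u)/\beta-1$.
\end{proof}

\begin{lemma}\label{lem:typical}
The following hold outside an event $\mathcal Z$ of probability at most $e^{-k}$.
\begin{enumerate}
\item[(i)] Every state of level $j$ has a pool of size at most $N_j$.
\item[(ii)] No state of level above $g$ is defective.
\item[(iii)] No two thin faces are near. No state with $r=0$ and $j\ge0$ is marked by $1$, and no state with $r\ge1$ is marked by $1/p_0$.
\item[(iv)] Every state of type $(j,r)$ has at most $e^{\kappa/2}$ descendants $(\sigma,r')$ with $r'\le r+g$ that are marked by $t_{j-m_j}$.
\item[(v)] For every state $(\tau,0)$, at most $C$ thin faces lie in cliques $\tau\cup\rho$ with $\rho\subseteq Q(\tau,0)$ and $|\tau\cup\rho|\le d+2$.
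\end{enumerate}
\end{lemma}

\begin{proof}
We include the failure of \eqref{eq:many} in $\mathcal Z$. There are $e^{O(D)}$ possible states.

(i) Fix $r$, and let $L_i$ be the maximum of $1$ and the numbers $|N(\tau)\cap V_{sp^{r-2}}|$ with $|\tau|=d-r-i$. Each of these is binomial with mean at most $Dp^{-i-3}$. A binomial variable of mean $\nu$ has $q$th moment at most $(\nu+q)^q$, and $n^{(k+1)/k^4}\le1/p$. So $\|L_i\|_{k^4}\le N_i/3$, and Markov's inequality applies. By H\"older's inequality we also have
\begin{equation}\label{eq:holder}
\EE\Bigl(\prod_{i=-1}^jL_i\Bigr)^M\le\prod_{i=-1}^jN_i^M\qquad(M\le k^2).
\end{equation}

(ii) By \eqref{eq:kill} and \eqref{eq:family}, a batch fails with probability at most $\exp(O(CD)-k^7D/2)$.

(iii) The first assertion follows from Lemma \ref{lem:low}. For the others, Lemma \ref{lem:marked} with $M=1$ gives the bound $\exp(-(p_0^{-1/2}-o(1))D)$ for each clique, and we use \eqref{eq:f}.

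(iv) Fix the state and a type $(j',r')$ of descendants, with $j'\le g$ and $r'\le r+g$. There are at most $\prod_{i\le j}L_i$ such descendants. Put $t=\max(t_{j-m_j},t_{j'})$ and
$$\Sigma=(1-k^{-1/5})(t-u_{j'}-2\beta_{j'})D-\sum_{i=-1}^j\log N_i .$$
Whether given sets are descendants depends only on the edges and labels in their union. So by Lemma \ref{lem:marked} and \eqref{eq:holder}, the probability that $M$ of the descendants, no two near, are marked by $t$ is at most $e^{-M\Sigma}$.

The sum in $\Sigma$ is $j^2\ell/2+O((j+2)\ell\log k)$. If $j\le k^{1/5}$ it is $O(k^{2/5}\ell)$, while the first term is $\Omega(k^{1/2}\ell)$. If $j>k^{1/5}$, the first term is at least
$$(1-k^{-1/5})\bigl(1-O(j^{-1/2})\bigr)(1+k^{-1/10})(J/j)^{1/2}\,j^2\ell/2 .$$
Considering $j\le J/2$ and $j>J/2$ separately gives $\Sigma=\Omega(k^{-1/10}j^2\ell)$. In all cases $\Sigma=\Omega(k^{0.3}\ell)$, so for $M=k^2$ the bound survives a union over all states and types.

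To pass from a descendant to a near one, we remove fewer than $2g$ vertices outside $\tau$ and add as many from the pool. By (i), each addition can be made in at most $N_{4g}$ ways. So each descendant is near at most $e^{O(g^2\ell)}$ others. The total to be bounded is therefore at most $(g+2)^2k^2e^{O(g^2\ell)}\le e^{\kappa/2}$.

(v) There are at most $(d+3)\prod_{i\le J}L_i$ candidate faces, and by (iii) we may assume that no two thin ones are near. The computation in (iv), with $j=J$, $j'=-1$ and $t=1$, shows that $C+1$ of them are thin with probability $\exp(-\Omega(Ck^{-1/10}D))$. This survives the union bound because $Ck^{-1/10}\to\infty$.
\end{proof}

Let $E(\x)$ be the event that $\mathcal Z$ occurs, or that some descendant of $\x$, possibly $\x$ itself, is defective and is marked at an unscaled time in $[t(\x),s)$. Let $E^+(\x)$ be the union of $E(\x)$, the events $E(\x')$ for the children $\x'$, and the event that $\x=(\tau,r)$ is defective and $\tau$ is not thin. Put
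$$\omega(\x)=\PP(E(\x)\mid\F_{t(\x)}).$$

\begin{lemma}\label{lem:step}
We have $\PP(E^+(\x)\mid\F_{t(\x)})\le\omega(\x)+\eta$. If $r=0$, then also $\PP(E(\x)\setminus\mathcal Z\mid\F_s)\le\eta$.
\end{lemma}

\begin{proof}
Suppose that $E(\x')\setminus E(\x)$ occurs for a child $\x'$. Then some defective descendant $\y=(\sigma,r')$ of $\x'$ is marked at an unscaled time in $[t(\x'),t(\x))$. Its scaled marking time is at least $t_{j-m_j}$. It is also at least $p^{r+1-r'}t_{-1}$, so $r'\le r+g$ by (iii). By (iv), $\y$ is among the first $e^{\kappa/2}$ descendants of $\x$ of its type to be marked after time $t(\x)$, with ties broken by a fixed rule.

For a fixed type $(j',r')$, these marking times are stopping times for the filtration $\F_t$ enlarged by $V^{r'}_{u_{j'}}$. By \eqref{eq:jump}, each state so marked is defective with conditional probability at most $2q_ge^{-\kappa}$. The total is at most $2(g+2)^2q_ge^{-\kappa/2}\le\eta/2$. The same argument, started at time $s$, proves the second assertion.

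Finally, suppose that $\x$ is defective, $\tau$ is not thin, and $E(\x)$ does not occur. By (ii) and (iii), $j\le g$ and $\x$ is never marked. So $h_\x(t_j)\le e^{-\kappa}$, and this case has conditional probability at most $q_ge^{-\kappa}\le\eta/2$.
\end{proof}

\subsection{The induction}

Let $\gamma_j=1/\Lambda$ for $0\le j\le j_0$, and $\gamma_j=1-j^{-2}$ for $j>j_0$. Put $c_{-1}=1/2$ and $c_j=\gamma_j^2c_{j-1}$. The $c_j$ decrease to a positive constant. For $\x=(\tau,r)$ with $\tau\in K$, let $K_\x=\lk_K(\tau)[Q(\x)]$.

\begin{lemma}\label{lem:induct}
Almost surely, if $\x=(\tau,r)$ has level $j$, $\tau\in K$ and $\omega(\x)<c_j$, then $V_{t(\x)}$ is a $j$-base of $K_\x$.
\end{lemma}

\begin{proof}
We use induction on $j$. We repeatedly use the fact that a statement determined by $\F_t$ is true if it has positive probability given $\F_t$.

Let $u=sp^ru_j$, and consider the martingale $M_t=\PP(E^+(\x)\mid\F_t)$. By Lemma \ref{lem:step}, $M_u<c_j+\eta$ with positive probability given $\F_{t(\x)}$, so we may assume this inequality. As $M_u<1$, the state $\x$ is not defective, and (i) and (v) of Lemma \ref{lem:typical} hold for $\tau$. Put $Y=K_\x[V_u]$. We will show that
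\begin{equation}\label{eq:goal}
Y\text{ is $\lambda_j$-exposed in degree } j .
\end{equation}

Assume this for the moment. Only the thin faces counted in (v) affect the $(j+1)$-skeleton of $K_\x$, and those that do so have at most $j+2$ vertices outside $\tau$. So the $(j+1)$-skeleton of $Y$ belongs to $\mathcal Y(\x)$, and one of the $q_j$ batches is disjoint from all these thin faces outside $\tau$. Each $y\in N(\tau)$ in that batch cones off the $j$-skeleton of $Y[N(y)]$ in $K_\x$. Since the batch does not fail,
\begin{equation}\label{eq:zero}
\HH_j(Y)\to\HH_j(K_\x[V_{t(\x)}])\quad\text{is zero.}
\end{equation}
For $j=-1$ we have $Y=\{\emptyset\}$, so \eqref{eq:goal} holds and we are done.

Let $j\ge0$, and let $\mathcal A$ be the event that every child satisfies $\omega(\x')\le\gamma_jc_{j-1}$. Since $\omega(\x')\le M_{t(\x')}$, Doob's inequality gives
$$\PP(\mathcal A\mid\F_u)\ge1-\gamma_j-O(\eta)>0 .$$
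On $\mathcal A$ the induction hypothesis applies to all children whose clique lies in $K$. The child $(\tau,r+1)$ shows that $K_\x[V_{t(\x)}]$ has no homology below degree $j$. The children $(\tau\cup v,r)$ show that $V_u$ is a $(j-1)$-base of every vertex link of $K_\x$. Both conclusions are determined by $\F_u$, so they hold. With \eqref{eq:zero} and (B2), they prove the lemma.

It remains to prove \eqref{eq:goal}. Use the times $a_i=sp^{r+1}t_i$. Every state $\y=(\sigma,r+1)$ of level $i<j$ with $\sigma\in K$ satisfies
\begin{equation}\label{eq:val}
\val_i(K_\y)\ge1-\bigl(\omega(\y)+(i+1)\eta\bigr)/c_{j-1}.
\end{equation}
Indeed, if the right side is positive, then $V_{a_i}$ is an $i$-base by the induction hypothesis. The vertex links of $K_\y$ are the complexes $K_{\y'}$ of children, and $\EE[\omega(\y')\mid\F_{a_i}]\le\omega(\y)+\eta$ by Lemma \ref{lem:step}. So \eqref{eq:val} follows by induction on $i$. Since $Y=K_{(\tau,r+1)}[V_u]$, we obtain
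$$\EE[\val_{j-1}(Y)\one_{\mathcal A}\mid\F_u]\ge(1-\gamma_j-O(k\eta))^2 .$$

Let $a=p_0$ if $j\le j_0$, and $a=1-1.4m_j/j$ otherwise. If $j_0$ and $\Lambda$ are large, then $a\ge p$ and $au_j\ge t_{j-m_j}$; for $j>j_0$ this uses $1.4<3/2$. On $\mathcal A$, the set $V_{au}$ is therefore a $(j-1)$-base of $Y$, and a $(j-m_j)$-base of the link of every face with $m_j$ vertices. By Lemma \ref{lem:gen} with $Y'=Y$, it $m_j$-generates $\HH_j(Y)$.

Now apply Lemma \ref{lem:exposed} with $I=j-1$. Here $1-a_I/(pu)=1-t_{j-1}/u_j$, which is at least $1/(2j+3)$, and at least $1-2/\Lambda$ if $j\le j_0$. So $Y$ is $\lambda$-exposed, where
$$\lambda\ge p_0^{-1}(1-2/\Lambda)^3\quad(j\le j_0),\qquad \lambda\ge\frac{e^{\sqrt j/20}}{4j^4(2j+3)}\quad(j>j_0).$$
For large $j_0$ and $\Lambda$ both bounds are at least $p_0^{-1/2}$, and the second exceeds $k^{10}$ when $j>g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
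With probability at least $1-e^{-k/2}$ we have $\PP(\mathcal Z\mid\F_s)\le e^{-k/2}$. Assume this. Then (v) and the first part of (iii) in Lemma \ref{lem:typical} hold, being determined by $\F_s$. This gives (b).

Let $\x=(\tau,0)$ be any state with $\tau\in K$. Lemma \ref{lem:step} gives $\EE[\omega(\x)\mid\F_s]\le\eta+e^{-k/2}<c_J$. So with positive conditional probability $V_{t(\x)}$ is a $(d-|\tau|)$-base of $K_\x$, and hence $V_s$ is one. Thus $\lk_K(\tau)[V_s]$ has no homology in degrees at most $d-|\tau|$. As this holds for all such $\tau$, we have (a).

For $\x=(\tau,0)$ of level $j$, let $\zeta(\x)$ be the probability, given $\F_{t(\x)}$, that every thin face $\sigma$ with $\tau\subseteq\sigma\subseteq\tau\cup Q(\x)$ has a common neighbor in $V_{st_{-1}}$. We claim that
$$\val_j(X[Q(\x)])\ge\zeta(\x)-\bigl(\omega(\x)+(j+1)\eta\bigr)/c_J .$$
Suppose that the right side is positive. Then these thin faces all have common neighbors in $V_{t(\x)}$, and Lemma \ref{lem:induct} applies unless $\tau$ itself is thin. By (b) and (B3), applied in each link, $V_{t(\x)}$ is a $j$-base of $X[Q(\x)]$. The conditional expectation of $\zeta$ for a child $(\tau\cup v,0)$ is at least $\zeta(\x)$, so the claim follows by induction, as \eqref{eq:val} did.

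At level $J$ we have $t(\x)=s$ and $\omega(\x)\le e^{-k/2}$. Under the hypothesis of (c), property (v) gives $\zeta(\x)\ge t_{-1}^C=\exp(-O(k^{1/9}\log k))$. This is much larger than $k\eta$, which proves (c).
\end{proof}

\begin{corollary}\label{cor:super}
If $\epsilon>0$ is fixed and $np^{k+1}\ge(1+\epsilon)D_0$, then w.h.p.\ $V\setminus v$ is a $k$-base of $X$ for every vertex $v$.
\end{corollary}

\begin{proof}
Assume $\epsilon\le1$. Take $J=d=k$, and choose $s\le1-\epsilon/4$ so that $D=(1+\epsilon/2)D_0$. By Lemma \ref{lem:low} and Proposition \ref{prop:main}(a), w.h.p.\ $K=X$ and $V_s$ is a $k$-base of $X$. So w.h.p.\ the probability of this given $G$ exceeds $s=\PP(v\in V_s)$. Then for each $v$ some $k$-base omits $v$, and we use (B1).
\end{proof}

\begin{proof}[Proof of part (1) of Theorem \ref{thm:main}]
Replace $k$ by the largest integer that satisfies the hypothesis. Then \eqref{eq:stand} holds, and Corollary \ref{cor:super} gives w.h.p.\ $\HH_i(X)=0$ for all $i\le k$. Since $p=n^{-o(1)}$, Theorem \ref{thm:prev} shows that $X$ is w.h.p.\ simply connected. Apply the Hurewicz theorem.
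\end{proof}

\section{Vanishing in the critical window}\label{sec:window}

At the threshold we can afford to discard almost no vertices. For the top levels we therefore use very short time steps, and pay for them with a larger factor $\Gamma$.

\begin{proposition}\label{prop:window}
Suppose that $k\ge\frac12(\log\log n)^{100}$, $np^{k+1}\le2D_0$ and $f_ke^{-np^{k+1}}\le\sqrt k$. Put $\delta=1/(k^2D_0)$. Then w.h.p.\ $V_p$ is a $(k-1)$-base of $X$, and either $G$ has a maximal clique with $k+1$ vertices or $V_{1-\delta}$ is a $k$-base of $X$.
\end{proposition}

\begin{proof}
Note that $\log(1/\delta)=O(\log\log n)=O(k^{0.01})$. By \eqref{eq:f} and \eqref{eq:ffine}, $np^{k+1}\ge(1-O(k^{-1}\log k))D_0$. Put
$$\theta=k^{-0.05},\qquad J=k-\lceil k^{0.92}\rceil,\qquad J'=k-\lceil0.6\,\theta k\rceil .$$
For $0\le r\le k-J$ let $d=k-r$ and
$$s_r=p^r(1-(2r+2)\delta),\qquad s_r'=p^r(1-(2r+1)\delta).$$
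If $d>J$, choose equally spaced times $s_r=w_{J+1}<\dots<w_{d+1}=s'_r$. Let $\mathcal G_r$ be the event that $V_{s'_r}$ is a $d$-base of $X$, and $\mathcal I_r$ the event that every $d$-face has a common neighbor in $V_{s_r}$.

Since $s_rnp^{d+1}=np^{k+1}-o(1)$ and $f_{i-1}/f_i=O(1/k)$ for $i\le k$, the event $\mathcal I_r$ fails with probability at most $\sqrt k\,(O(1/k))^r$ for $r\ge1$. The expected number of $k$-faces with a common neighbor in $V$ but none in $V_{s_0}$ is $O(\sqrt k\,\delta D_0)=o(1)$. So it suffices to show that w.h.p.\ $\mathcal G_1$ holds and $\mathcal I_0$ implies $\mathcal G_0$.

Let $\mathcal E$ be the event that the following hold for every $r$.
\begin{itemize}
\item $\mathcal I_r$ holds if $r\ge1$.
\item The conclusions of Proposition \ref{prop:main} hold for $d=k-r$, with each of $(s_r,J)$, $(s'_r,J)$ and $((1-\theta)s_r,J')$ in place of $(s,J)$.
\item Let $J<j\le d$, let $\tau$ be a clique with $d-j$ vertices, and let $Y=X[N(\tau)\cap V_{w_j}]$. If $Y$ is $e^{\sqrt k}$-exposed in degree $j$, then $\HH_j(Y)$ maps to zero in $\HH_j(X[N(\tau)\cap V_{w_{j+1}}])$.
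\end{itemize}
The hypotheses of Proposition \ref{prop:main} are met because $J^2\le(1-k^{-0.08})k^2$ and $J'^2\le(1-1.1\theta)k^2$. By \eqref{eq:kill}, the third item fails with probability at most $\exp(O(k\log n)-e^{\sqrt k}/3k^3)+e^{-\sqrt n}=o(1)$. Thus $\mathcal E$ holds w.h.p.

On $\mathcal E\cap\mathcal I_r$, parts (a) and (b) of Proposition \ref{prop:main}, together with (B3), show that
\begin{equation}\label{eq:start}
V_{s_r}\text{ is a $J$-base of $\lk_X\tau$ whenever }|\tau|=d-J .
\end{equation}
In particular $\mathcal E$ implies $\mathcal G_{k-J}$. Fix $r<k-J$, and put $\mathcal A=\mathcal E\cap\mathcal I_r\cap\mathcal G_{r+1}$. We will show that $\PP(\mathcal A\setminus\mathcal G_r)\le k^{-2}$; summing over $r$ then finishes the proof. The probability that $\mathcal A$ occurs while $\PP(\mathcal A\mid\F_{w_j})<k^{-3}$ is at most $k^{-3}$. So we may assume that $\mathcal A$ occurs and that $\PP(\mathcal A\mid\F_{w_j})\ge k^{-3}$ for all $J<j\le d$.

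Let $j$, $\tau$ and $Y$ be as in the third item. We apply Lemma \ref{lem:exposed} with
$$u=w_j,\quad I=J,\quad a_i=s'_{r+1}t_{\min(i,J)},\quad a=1-\theta,\quad m=j-J' .$$
Then $1-a_I/(pu)\ge\delta$, $m\ge k^{0.95}/2$ and $(1-a)j\ge1.4m$.

On $\mathcal A$, the set $V_{s'_{r+1}}$ is a $(j-1)$-base of $Y$. Since $a_J=\dots=a_{j-1}$, part (c) of Proposition \ref{prop:main}, for $d-1$ and $(s'_{r+1},J)$, gives $\val_{j-1}(Y)\ge\eta$.

Let $K$ be the complex supplied by that proposition for $d$ and $((1-\theta)s_r,J')$, and let $Y'=Y\cap\lk_K\tau$. On $\mathcal A$ the map $\HH_j(Y')\to\HH_j(Y)$ is onto, by $\mathcal I_r$, (b) and (B3). By (a) and Lemma \ref{lem:gen}, $V_{au}$ then $m$-generates $\HH_j(Y)$. So $Y$ is $\lambda$-exposed with
$$\lambda\ge e^{m/20}\,\delta^{k-J}\,\eta\,k^{-3}\ge\exp\bigl(k^{0.95}/40-O(k^{0.93})\bigr)\ge e^{\sqrt k}.$$

It follows by induction on $j$ that $V_{w_{j+1}}$ is a $j$-base of $\lk_X\tau$ whenever $|\tau|=d-j$. The case $j=J$ is \eqref{eq:start}. For $j>J$, the homology of $X[N(\tau)\cap V_{w_{j+1}}]$ vanishes below degree $j$ by $\mathcal G_{r+1}$, and in degree $j$ by (B2) and the third item. The case $j=d$ is $\mathcal G_r$.
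\end{proof}

\section{Non-vanishing homology}\label{sec:non}

As in \cite{K14}, the indicator function of a maximal clique is a cocycle. We show that it is not a coboundary by constructing a cycle through the clique.

\begin{lemma}\label{lem:cycle}
Let $\sigma=\{v_0,\dots,v_d\}$ be a maximal clique. If $V\setminus v_i$ is a $(d-1)$-base of $X$ for each $i$, then $H^d(X,\Q)\ne0$.
\end{lemma}

\begin{proof}
Let $L_i=\lk_X\{v_{i+1},\dots,v_d\}$. We construct $i$-cycles $z_i$ of $L_i$ in which $\{v_0,\dots,v_i\}$ has coefficient $\pm1$, starting with the empty face for $i=-1$. By hypothesis $z_{i-1}=\partial c$ for a chain $c$ of $L_i[V\setminus v_i]$, and we put $z_i=v_i*z_{i-1}-c$. The indicator cocycle of $\sigma$ takes the value $\pm1$ on $z_d$.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem \ref{thm:main}]
The hypotheses imply \eqref{eq:stand}. By \eqref{eq:f} and Lemma \ref{lem:second}, w.h.p.\ there is a maximal clique with $k+1$ vertices. Apply Corollary \ref{cor:super} with $k-1$ in place of $k$, and then Lemma \ref{lem:cycle}.
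\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
It suffices to find, w.h.p., an integer $d$ and a maximal clique $\sigma$ satisfying the hypothesis of Lemma \ref{lem:cycle}. Indeed, $V$ is then a $(d-1)$-base. So every clique with at most $d$ vertices has a common neighbor, $\mu=d+1$, and the $d$-skeleton is Cohen--Macaulay over $\Z$. Connectivity follows from Theorem \ref{thm:prev} and the Hurewicz theorem.

Let $k$ be the largest integer with $np^{k+1}\ge1$ and $f_ke^{-np^{k+1}}\le\sqrt k$. Every positive $k$ with $np^{k+1}\ge\log^3n$ has these properties, so \eqref{eq:stand} holds and $k\ge\frac12(\log\log n)^{100}$. By maximality and \eqref{eq:f}, $f_{k+1}e^{-np^{k+2}}\to\infty$. So w.h.p.\ there is a maximal clique with $k+2$ vertices. If $np^{k+1}\ge p_0^{-1/2}D_0$, we are done by Corollary \ref{cor:super}, with $d=k+1$.

Otherwise Proposition \ref{prop:window} applies. Since $p\le p_0$, the argument of Corollary \ref{cor:super} shows that w.h.p.\ every $V\setminus v$ is a $(k-1)$-base. If there is a maximal clique with $k+1$ vertices, we take $d=k$. If not, we may assume that $V_{1-\delta}$ is a $k$-base. Now $np^{k+2}\le p_0^{1/2}D_0$ and $(\delta/2)^{k+2}=e^{-o(D_0)}$. Applying Lemma \ref{lem:second} given the labels, we find w.h.p.\ a maximal clique $\sigma$ with $k+2$ vertices in $V\setminus V_{1-\delta}$. By (B1) it satisfies the hypothesis with $d=k+1$.
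\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:half}]
Let $k\sim\log_2n$, so that $D_0\sim\frac12\log2\cdot\log_2^2n$. If $n2^{-k-1}\ge(1+\epsilon)D_0$, then w.h.p.\ $X$ is $k$-connected, by Theorem \ref{thm:main}. If $n2^{-k-1}\le(1-\epsilon)D_0$, then w.h.p.\ $\mu\le k+1$ by Lemma \ref{lem:second}, and $X$ is not $k$-connected by Theorem \ref{thm:exact}. Solve for $k$.
\end{proof}

\section{Comments}\label{sec:comments}

By passing to subsequences, part (1) of Theorem \ref{thm:main} and Kahle's theorem together give w.h.p.\ $H^k(X,\Q)=0$ for every function $k(n)\ge1$, whenever $p\le p_0$ and $np^{k+1}\ge(1+\epsilon)(k/2+1)\log n$. Our argument says nothing new about fixed $k$.

We have not proved Theorem \ref{thm:exact} for all $p=n^{-o(1)}$. The lower bound on $p$ is used only in Section \ref{sec:window}, where the gain $\exp(\Omega(k^{0.95}))$ has to absorb powers of $\log n$. We also do not treat $p\to1$, where $X$ is the independence complex of a sparse random graph.

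The range in part (2) of Theorem \ref{thm:main} extends down to the threshold for degree $k-1$. This shows that the threshold is sharp, but for fixed $k$ non-vanishing is known from $np^k\ge k+1+\epsilon$ on. We expect the analogous statement for growing $k$.

\begin{conjecture}
Fix $\epsilon>0$ and $p_0<1$, and let $k\to\infty$ and $p\le p_0$. If $np^k/k\to\infty$ and $np^{k+1}\le(1-\epsilon)\frac k2\log n$, then w.h.p.\ $H^k(X,\Q)\neq0$.
\end{conjecture}

For $p=1/2$ this would give nonzero homology in about $\log_2\log_2n$ consecutive degrees.

\begin{thebibliography}{99}

\bibitem{CJ} L. Clark and D. Johnson, The independent domination number of a random graph, {\it Discuss. Math. Graph Theory} 31 (2011), 129--142.

\bibitem{Dan} H. E. Daniels, The statistical theory of the strength of bundles of threads. I, {\it Proc. Roy. Soc. London Ser. A} 183 (1945), 405--435.

\bibitem{DHK} B. DeMarco, A. Hamm and J. Kahn, On the triangle space of a random graph, {\it J. Comb.} 4 (2013), 229--249.

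\bibitem{ER} P. Erd\H{o}s and A. R\'enyi, On random graphs. I, {\it Publ. Math. Debrecen} 6 (1959), 290--297.

\bibitem{Gar} H. Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, {\it Ann. of Math.} 97 (1973), 375--423.

\bibitem{HKP} C. Hoffman, M. Kahle and E. Paquette, The threshold for integer homology in random $d$-complexes, {\it Discrete Comput. Geom.} 57 (2017), 810--823.

\bibitem{K09} M. Kahle, Topology of random clique complexes, {\it Discrete Math.} 309 (2009), 1658--1671.

\bibitem{K14} M. Kahle, Sharp vanishing thresholds for cohomology of random flag complexes, {\it Ann. of Math.} 179 (2014), 1085--1107.

\bibitem{Kal} G. Kalai, Enumeration of $\Q$-acyclic simplicial complexes, {\it Israel J. Math.} 45 (1983), 337--351.

\bibitem{LP} T. {\L}uczak and Y. Peled, Integral homology of random simplicial complexes, {\it Discrete Comput. Geom.} 59 (2018), 131--142.

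\bibitem{Meh} M. Mehta, Integer homology of random flag complexes and bouquets of 3-spheres, arXiv:2612.49161.

\bibitem{Mes} R. Meshulam, The clique complex and hypergraph matching, {\it Combinatorica} 21 (2001), 89--94.

\bibitem{NP} A. Newman and E. Paquette, The integer homology threshold in $Y_d(n,p)$, {\it Proc. Amer. Math. Soc.} 151 (2023); arXiv:1808.10647.

\end{thebibliography}

\end{document}
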